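\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\one}{{\bf 1}}
\newcommand{\increment}{\textsc{Increment}}
\newcommand{\fourcolor}{\textsc{Four-Color}}

\title{Coloring $k$-colorable graphs using smaller palettes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We give randomized polynomial time algorithms with the following guarantees:
\begin{itemize}
\item For fixed $k$ and $\eps>0$, a $k$-colorable graph on $n$ vertices is
colored with $O(n^{1-1/\log_2k+\eps})$ colors. The exponents of Halperin,
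Nathaniel and Zwick, and the recent ones of Deguchi, Kawarabayashi, Yoneda and
Yoneda, are $1-\Theta(1/k)$. A recent theorem of Lovett implies
$1-\Omega(1/\log^2k)$.
\item A 4-colorable graph is colored with $O(n^{3/10})$ colors. For
$k=5,6,7,8$ the exponents are $0.394$, $0.461$, $0.515$ and $0.555$. Altogether,
the best known exponent is lowered for every $k\ge4$.
\item The chromatic number and the independence number of an arbitrary graph are
approximated within a ratio of $n/2^{\Omega(\sqrt{\log n})}$. For the
independence number, Lovett obtained $n/2^{\Omega((\log n)^{1/3})}$ in
quasi-polynomial time.
\end{itemize}
The main tool is a procedure that receives a graph with a large independent set
and finds either a large sparse subgraph, or a subgraph in which the independent
set is denser. It combines a sharper form of an argument of Lovett with a
maximum entropy cutting plane method, which takes the place of the Lasserre
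hierarchy. The result for $k=4$ also uses a new count of common neighborhoods.
\end{abstract}

\section{Introduction}

\begin{table}[t]
\renewcommand{\arraystretch}{1.5}
\begin{center}
\begin{tabular}{||c|c|c|c|c|c|c||}\hline\hline
{\bf Coloring algorithm} & $k=4$ & $k=5$ & $k=6$ & $k=7$ & $k=8$ & large $k$\\
\hline\hline
Halperin {\em et al.\/} \cite{HNZ02} & 0.368 & 0.469 & 0.544 & 0.601 & 0.646 &
$1-\Theta(1/k)$\\ \hline
Deguchi {\em et al.\/} \cite{DKYY26} & 0.310 & 0.409 & 0.483 & 0.540 & 0.587 &
$1-\Theta(1/k)$\\ \hline
The two combined & 0.304 & 0.399 & 0.474 & 0.533 & 0.580 & $1-\Theta(1/k)$\\
\hline
Implied by Lovett \cite{Lov26} & & & & & & $1-\Omega(1/\log^2k)$\\ \hline
{\bf This paper} & {\bf 0.3} & {\bf 0.394} & {\bf 0.461} & {\bf 0.515} &
{\bf 0.555} & $1-1/\log_2k+\eps$\\ \hline\hline
\end{tabular}
\end{center}
\caption{\label{T-comparison}Exponents of $n$ in the number of colors. The second
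and third rows are calculated in Appendix~\ref{A-compare}.}
\end{table}

It is NP-hard to color a 3-colorable graph with five colors \cite{BBKO21}, and
recent preprints claim the same for any constant number of colors (see
\cite{Ope26} and the discussion in \cite{DKYY26}). The known polynomial time
algorithms use a polynomial number of colors. The combinatorial algorithms of
Wigderson \cite{Wig83} and Blum \cite{Blu94} were followed by the semidefinite
programming algorithm of Karger, Motwani and Sudan \cite{KMS98}, and then by many
refinements, among them \cite{BK97,Chl07,KTY24,BHL26}. The current record for
$k=3$ is the $O(n^{0.1537})$ bound of Deguchi, Kawarabayashi, Yoneda and Yoneda
\cite{DKYY26}.

For $k$-colorable graphs, the exponent obtained by Karger {\em et al.\/} is
$1-3/(k+1)$. Halperin, Nathaniel and Zwick \cite{HNZ02} lowered it for every
$k\ge4$, reaching $7/19$ for $k=4$. Deguchi {\em et al.\/} found a better way of
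rounding vector colorings, which gives $1-4/(k+2)$, and slightly less when
combined with the older techniques. All these exponents are $1-\Theta(1/k)$. By
a result of Feige, Langberg and Schechtman \cite{FLS04}, this cannot be avoided
if all we use is that the graph is vector $k$-colorable.

The work closest to ours is that of Lovett \cite{Lov26}. Given a graph with an
independent set of size $2^{-t}n$, he finds, in $n^{O(t)}$ time, a set of
$2^{-O(t^2h)}n$ vertices whose edge density is at most $2^{-h}$. He deduces a
quasi-polynomial time algorithm that approximates the independence number within
$n/2^{\Omega((\log n)^{1/3})}$. Two more consequences follow at once. Taking
$h=\Theta(t^{-2}\log n)$ gives a coloring of $k$-colorable graphs with
$n^{1-\Omega(1/\log^2k)}$ colors. Running his algorithm on blocks of
$2^{\Theta(t^3)}$ vertices gives the ratio $n/2^{\Omega((\log n)^{1/4})}$ in
polynomial time. We count both as known.

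We show that if a graph has an independent set of size $n/k$, where $k\ge2$ is
fixed, then an independent set of size $\Omega(n^{1/\log_2k-\eps})$ can be found
in polynomial time (Theorem~\ref{T-indep}). The corresponding exponent of Alon
and Kahale \cite{AK98} is $3/(k+1)$. Our coloring bound for general $k$ follows
directly. The order $1/\log k$ is a natural barrier: improving the independent
set exponent by an unbounded factor would give $O(n^\eps)$-colorings of
$k$-colorable graphs for all $k$ and $\eps$. This is open even for $k=3$, where
it is conjectured in \cite{DKYY26}.

We start from Lovett's observation that, in a dense graph, conditioning a
semidefinite solution on one vertex raises the marginals of many other vertices.
We add two ideas. The first is to keep track of the size of the increase. If only
a few marginals increase, then they increase by a large factor, and the losses of
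successive steps telescope. This saves a factor of $\log k$. The second is to
replace conditioning by a random choice from a list of vertex sets, which is
produced by a short sequence of maximum entropy solutions of the basic
semidefinite program. This keeps the running time polynomial for $k$ as large as
$2^{\Omega(\sqrt{\log n})}$, and gives the approximation ratio
$n/2^{\Omega(\sqrt{\log n})}$ (Theorem~\ref{T-approx}). The classical polynomial
time ratios, due to Halld\'orsson \cite{Hal93} for coloring and to Feige
\cite{Fei04} for independent sets, are $O(n(\log\log n)^2/\log^3n)$.

For $5\le k\le14$ we combine our procedure with the rounding algorithm of
\cite{DKYY26}, and for $k=4$ we add a combinatorial argument. The resulting
exponents (Theorem~\ref{T-color} and Table~\ref{T-comparison}) are smaller, for
every $k\ge4$, even than those obtained by inserting the results of
\cite{DKYY26} into the algorithm of \cite{HNZ02}. Only these bounds for $k\le14$
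depend on \cite{DKYY26}. We do not improve the record for $k=3$.

Section~\ref{S-Lovett} sharpens Lovett's argument, and Section~\ref{S-increment}
turns it into an algorithm. Section~\ref{S-indep} uses this algorithm to find
independent sets. Section~\ref{S-Blum} recalls two tools of Blum, and
Section~\ref{S-color} derives the coloring results. Open problems appear in
Section~\ref{S-concl}.

Throughout, $\log$ is the logarithm to base 2, and algorithms may be randomized.
Independent sets and colorings can be verified, so the probability of failure can
be made exponentially small by repetition. A subroutine that exceeds its time
bound is stopped, so it may safely be run on inputs that violate its promise.

\section{A refined analysis of the argument of Lovett}
\label{S-Lovett}

A {\em vector $\ell$-coloring\/} of a graph \cite{KMS98}, where $\ell>1$ is real,
assigns unit vectors to the vertices so that adjacent vertices have inner product
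at most $-1/(\ell-1)$. The {\em density\/} $\rho(W)$ of a nonempty vertex set $W$
is the fraction of ordered pairs in $W\times W$ that are edges. We work with the
matrix form of Lov\'asz's relaxation of the independent set problem (see
\cite{GLS93}).

\begin{definition}
For a graph $G=(V,E)$, let $\cP(G)$ be the set of symmetric $V\times V$ matrices
$Y$ such that $Y_{xy}=0$ for every $xy\in E$, and
$$\begin{pmatrix}1&\mu^T\\ \mu&Y\end{pmatrix}\succeq0\;,\qquad
\mbox{where } \mu_x=Y_{xx}\;.$$
\end{definition}

The set $\cP(G)$ is convex, and it contains $\one_I\one_I^T$ for every
independent set $I$. Its members satisfy $Y\succeq\mu\mu^T$, so $0\le\mu_x\le1$
and $|Y_{xy}|\le1$. We think of $\mu_x$ as the probability that $x$ is in a
random independent set, and of $Y_{xy}/\mu_x$ as the conditional probability of
$y$ given $x$.

In the next two lemmas $Y\in\cP(G)$, $\ell>1$, and $W$ is a nonempty set of
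vertices with $\mu_x\ge1/\ell$ for all $x\in W$. We put
$$M_{xy}\;=\;\frac{Y_{xy}}{\mu_x\mu_y}-1\qquad(x,y\in W)\;.$$

\begin{lemma}\label{L-vector}
The matrix $M$ is positive semidefinite, $M_{xy}=-1$ on edges, and
$|M_{xy}|\le\ell-1$ for all $x,y\in W$. The graph $G[W]$ is vector
$\ell$-colorable.
\end{lemma}

\begin{proof}
We obtain $M$ from $Y-\mu\mu^T$ by dividing row $x$ and column $x$ by $\mu_x$,
for each $x$. Hence $M\succeq0$. Its diagonal entries are $1/\mu_x-1\le\ell-1$,
and this bounds all its entries. If we raise the diagonal entries to $\ell-1$ and
divide by $\ell-1$, we get the Gram matrix of a vector $\ell$-coloring.
\end{proof}

Lovett \cite{Lov26}, inspired by Kelley and Meka \cite{KM23}, uses an odd
entrywise power of $M$ to show that, if $W$ is dense, then many entries of $M$
are at least $1/2$. We use the same inequality, but let the threshold vary.

\begin{lemma}\label{L-star}
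Let $0<p\le\rho(W)$ and let $j$ be a positive odd integer. Put
\begin{equation}\label{E-param}
\theta_0=(p/2)^{1/j}\qquad\mbox{and}\qquad\Lambda=2\ln(2\ell^j/p)\;.
\end{equation}
Then we can find, in polynomial time, a vertex $x\in W$, a number
$\theta\in[\theta_0,\ell-1]$ and a set $B\subseteq W$ such that
$$|B|\;\ge\;\frac{p\,|W|}{\Lambda\,\theta^j}\qquad\mbox{and}\qquad
Y_{xy}\;\ge\;\frac{1+\theta}{\ell}\,\mu_x\quad\mbox{for all }y\in B\;.$$
\end{lemma}

\begin{proof}
As $W$ contains an edge, Lemma~\ref{L-vector} gives $\ell-1\ge1>\theta_0$. Let
$Z=M_{xy}$, where $x$ and $y$ are independent and uniform in $W$. By the Schur
product theorem the matrix $(M_{xy}^j)$ is positive semidefinite, so
$E[Z^j]\ge0$. Since $j$ is odd and $\Pr[Z=-1]\ge p$, it follows that
$E[\max\{Z,0\}^j]\ge p$.

Suppose that $\Pr[Z\ge\theta]<p/(\Lambda\theta^j)$ for all
$\theta\in[\theta_0,\ell-1]$. As $Z\le\ell-1$, we get
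$$p\;\le\;\int_0^{\ell-1}j\theta^{j-1}\Pr[Z\ge\theta]\,d\theta
\;\le\;\theta_0^j+\frac{p}{\Lambda}\,j\ln\frac{\ell-1}{\theta_0}
\;<\;\frac p2+\frac p2\;,$$
which is impossible. Hence, for some $\theta$ in this range and some $x$, the set
$B=\{y\in W\mid M_{xy}\ge\theta\}$ has the required size. For $y\in B$ we have
$Y_{xy}\ge(1+\theta)\mu_x\mu_y\ge(1+\theta)\mu_x/\ell$. We may raise $\theta$ to
$\min_{y\in B}M_{xy}$. It is therefore enough to try the entries of $M$ that are
at least $\theta_0$, and to maximize $|B|\theta^j$.
\end{proof}

\section{Conditioning without a hierarchy}
\label{S-increment}

According to $Y$, the independent set occupies a fraction of at least
$(1+\theta)/\ell$ of the set $B$ whenever it contains $x$. This prediction may be
false for every actual independent set. Lovett continues with the conditioned
solution instead, at the cost of one level of the Lasserre hierarchy per step. We
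show that it is possible to generate predictions of which a noticeable fraction
are true.

\begin{theorem}\label{T-increment}
There is an algorithm that receives a graph $G$ on $m$ vertices, rationals
$\ell>1$ and $\eps,p\in(0,1]$, and a positive odd integer $j$, and runs in time
polynomial in $\ell$, $1/\eps$, $j$ and the length of the input. It either fails
or returns one of the following, with $\theta_0$ and $\Lambda$ as
in~(\ref{E-param}):
\begin{enumerate}
\item[(a)] A set $W$ such that $|W|\ge\eps m/(4\ell)$, $\rho(W)\le p$, and $G[W]$
is vector $\ell$-colorable.
\item[(b)] A number $\theta\in[\theta_0,\ell-1]$ and a set $B$ such that
$|B|\ge\eps pm/(4\ell\Lambda\theta^j)$.
\end{enumerate}
Suppose that $G$ has an independent set $I$ with $|I|\ge(1+\eps)m/\ell$. Then,
with probability $\Omega(\eps^5/(\ell^8\log(m+1)))$, the algorithm either returns
(a), or returns (b) with
\begin{equation}\label{E-true}
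|I\cap B|\;\ge\;\frac{1+\theta}{(1+\eps)\ell}\,|B|\;.
\end{equation}
\end{theorem}

We make many predictions at once. If nearly all of them are false, their sum is a
linear inequality that separates $Y$ from $\one_I\one_I^T$. We arrange for this
inequality to have bounded operator norm, and an entropy argument then shows that
there cannot be many such rounds. This use of entropy is familiar from the matrix
multiplicative weights method \cite{TRW05,AK16}. Guruswami and Sinop \cite{GS12}
used a different interleaving of rounding and cutting to avoid solving a whole
hierarchy.

Write $\langle A,Y\rangle=\tr(AY)$. Let $\|\cdot\|$ be the operator norm and
$\|\cdot\|_1$ the trace norm, so that $|\langle A,Y\rangle|\le\|A\|\,\|Y\|_1$.
For $Y\in\cP(G)$, let $\hat Y$ be the block diagonal matrix with blocks $Y/m$ and
$1-\tr(Y)/m$. It is positive semidefinite and has trace 1. Its entropy
$S(Y)=-\tr(\hat Y\ln\hat Y)$ lies in $[0,\ln(m+1)]$.

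\begin{claim}\label{C-entropy}
If $Y,Y'\in\cP(G)$, then
$$S\Bigl(\frac{Y+Y'}2\Bigr)\;\ge\;\frac{S(Y)+S(Y')}2+
\frac{\|Y-Y'\|_1^2}{8m^2}\;.$$
\end{claim}

\begin{proof}
The quantum Pinsker inequality (see \cite[Chapter 5]{Wat18}) states that
$D(X\|X')=\tr(X(\ln X-\ln X'))$ is at least $\frac12\|X-X'\|_1^2$, for all
positive semidefinite $X,X'$ of trace~1. Let $X=(\hat Y+\hat Y')/2$. Then
$S(\frac{Y+Y'}2)-\frac12(S(Y)+S(Y'))=
\frac12D(\hat Y\|X)+\frac12D(\hat Y'\|X)$. Both $\hat Y$ and $\hat Y'$ differ
from $X$ by at least $\|Y-Y'\|_1/(2m)$ in trace norm.
\end{proof}

The algorithm uses the parameters
$$\sigma=\frac{\eps}{2\ell}\;,\quad\nu=\frac{\eps}{6\ell^2}\;,\quad
r=\Bigl\lceil\frac{\sigma m}4\Bigr\rceil\;,\quad\gamma=\frac{\nu\sigma}{12}\;,
\quad T=\Bigl\lceil\frac{8}{\gamma^2}\Bigr\rceil\cdot\lceil\log(m+1)\rceil\;.$$
Note that $\nu r\ge3\gamma m$.

\noindent\hrulefill

\noindent{\bf Algorithm \increment:}\\[3pt]
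Let $\cQ_1=\{Y\in\cP(G)\mid\tr(Y)\ge m/\ell+\sigma m\}$. Choose $t^*$ uniformly
from $\{1,\ldots,T\}$. For $t=1,\ldots,t^*$, perform the following round.
\begin{enumerate}
\item Find $Y_t\in\cQ_t$ whose entropy is within $\gamma^2/16$ of the maximum
over $\cQ_t$. Fail if none is found in the allotted time. Let $\mu$ be the
diagonal of $Y_t$, and let $U=\{x\mid\mu_x\ge1/\ell\}$.
\item For $i=1,\ldots,r$, construct a triple $(x_i,\theta_i,B_i)$ as follows. The
{\em load\/} of a vertex $y$ is the sum of $1/|B_{i'}|$ over the sets $B_{i'}$
constructed so far in this round that contain $y$. Let $W$ consist of the
vertices of $U\setminus\{x_1,\ldots,x_{i-1}\}$ whose load is at most 1. If
$\rho(W)\le p$, return $W$ and stop. Otherwise, obtain the triple by applying
Lemma~\ref{L-star} to $Y_t$ and $W$.
\item Put $\delta_i=(1+\theta_i)/((1+\eps)\ell)$. Let $A_t$ be the symmetric
matrix such that, for every symmetric $Y$,
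\begin{equation}\label{E-cut}
\langle A_t,Y\rangle\;=\;\sum_{i=1}^r\Bigl(\frac1{|B_i|}\sum_{y\in B_i}Y_{x_iy}
-\delta_iY_{x_ix_i}\Bigr)\;.
\end{equation}
Let $\cQ_{t+1}=\{Y\in\cQ_t\mid\langle A_t,Y\rangle\le2\nu r\}$.
\end{enumerate}
After round $t^*$, return the pair $(\theta_i,B_i)$ of that round for a uniformly
random $i$.

\noindent\hrulefill

\begin{proof}[Proof of Theorem~\ref{T-increment}]
Consider one round. As $\tr(Y_t)\le|U|+m/\ell$, we have $|U|\ge\sigma m$. Before
triple $i$ is constructed the total load is $i-1$, so at most $i-1$ vertices have
load above~1. Thus $|W|\ge\sigma m-2(r-1)\ge\sigma m/2=\eps m/(4\ell)$. By
Lemmas~\ref{L-vector} and~\ref{L-star}, any output has the form (a) or (b).

We next show that every completed round satisfies
\begin{equation}\label{E-A}
\|A_t\|\le3\qquad\mbox{and}\qquad\langle A_t,Y_t\rangle\ge3\nu r\;.
\end{equation}
Let $C$ be the matrix with $C_{x_iy}=1/|B_i|$ for $y\in B_i$, and with zeros
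elsewhere. Its row sums are at most 1, as the $x_i$ are distinct. Its column sums
are the final loads, which are at most 2. The norm of a nonnegative matrix is at
most the geometric mean of its largest row sum and its largest column sum, so
$\|C\|\le\sqrt2$. Now $A_t$ differs from $(C+C^T)/2$ by a diagonal matrix whose
nonzero entries are the $\delta_i$, and $1/(2\ell)\le\delta_i\le1$. This gives
the first inequality. By Lemma~\ref{L-star}, term $i$ of (\ref{E-cut}), evaluated
at $Y_t$, is at least $\eps\delta_i\mu_{x_i}\ge\eps/(2\ell^2)=3\nu$. This gives
the second.

Now let $I$ be as in the theorem, and let $Y^*=\one_I\one_I^T$. The rounds are
deterministic, and $t^*$ only decides how many of them are run. Call round $t$
{\em bad\/} if it is completed and $\langle A_t,Y^*\rangle\le\nu r$.

Suppose that all the rounds before round $t$ are bad. We claim that step~1 of
round $t$ takes polynomial time. The matrix $Y^*$ satisfies the trace constraint
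with slack $\sigma m$, and each added constraint with slack $\nu r\ge3\gamma m$.
Members of $\cP(G)$ have trace norm at most $m$, so
$$\cQ_t\;\supseteq\;(1-\gamma/2)\,Y^*+(\gamma/2)\,\cP(G)\;.$$
The matrices $\one_J\one_J^T$, where $J$ is independent and $|J|\le2$, are the
vertices of an integral simplex in $\cP(G)$. This simplex has full dimension in
the space of symmetric matrices that vanish on the edges. Hence, within this
space, the bounded set $\cQ_t$ contains a ball whose radius has polynomial bit
length. It also has a polynomial time separation oracle, and $S$ is concave and
can be evaluated to any precision. The ellipsoid method \cite{GLS93} therefore
finds a suitable rational $Y_t\in\cQ_t$ within a polynomial time bound. This is
the time that we allot to step~1.

Rounds $1,\ldots,T$ cannot all be bad. If they are, put $Y_{T+1}=Y^*\in
\cQ_{T+1}$. For each $t\le T$ we have $Y_{t+1}\in\cQ_{t+1}$, so (\ref{E-A}) gives
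$\|Y_t-Y_{t+1}\|_1\ge\nu r/3\ge\gamma m$. The midpoint of $Y_t$ and $Y_{t+1}$
lies in $\cQ_t$. By Claim~\ref{C-entropy} and the choice of $Y_t$,
$$S(Y_t)+\frac{\gamma^2}{16}\;\ge\;\frac{S(Y_t)+S(Y_{t+1})}2+\frac{\gamma^2}8\;.$$
Thus $S(Y_{t+1})\le S(Y_t)-\gamma^2/8$, and
$S(Y^*)\le\ln(m+1)-T\gamma^2/8<0$, a contradiction.

With probability $1/T$, round $t^*$ is the first round that is not bad. Its
step~1 succeeds, so either it returns (a), or
$$\nu r\;<\;\langle A_{t^*},Y^*\rangle\;=\;
\sum_{i:\,x_i\in I}\Bigl(\frac{|I\cap B_i|}{|B_i|}-\delta_i\Bigr)\;.$$
Each term is at most 1, so in the latter case more than $\nu r$ of the pairs
$(\theta_i,B_i)$ satisfy (\ref{E-true}). The probability of success is thus at
least $\nu/T=\Omega(\eps^5/(\ell^8\log(m+1)))$.
\end{proof}

\section{The Alon-Kahale bound and its improvement}
\label{S-indep}

\begin{definition}
Let $k\ge1$ be real. An exponent $\phi$ is {\em attainable for $k$} if, for every
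$\eps>0$, there is a polynomial time algorithm that finds an independent set of
size $\Omega(n^{\phi-\eps})$ in any $n$-vertex graph that has one of size at
least $n/k$.
\end{definition}

Alon and Kahale \cite{AK98}, as extended in \cite{HNZ02}, attain $3/(k+1)$ for
integers $k\ge2$. We prove three theorems. The first is our main bound, the
second is better for small $k$, and the third lets $k$ grow with $n$.

\begin{theorem}\label{T-indep}
The exponent $1/\log k$ is attainable for every real $k\ge2$.
\end{theorem}

\begin{theorem}\label{T-small}
Let $a_5=1.649$, $a_6=1.853$, $a_7=2.059$, and
$a_k=1+(1-\frac2k)(0.5+0.145k)$ for $k=8,\ldots,14$. Then $1/a_k$ is attainable
for $k=5,\ldots,14$.
\end{theorem}

\begin{theorem}\label{T-growing}
There are absolute constants $c,c'>0$ and an $O(n^{c'})$ time algorithm with the
following property. Given an integer $k$ with $2\le k\le2^{c\sqrt{\log n}}$ and
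an $n$-vertex graph with an independent set of size at least $n/k$, it finds an
independent set of size at least $\frac14n^{c/\log k}$.
\end{theorem}

Sparse subgraphs will be handled by known rounding algorithms. For $k\ge2$ and
$0<\beta\le1$, let
$$R_1(k,\beta)=1-\frac{(k-2)\beta}{k}\qquad\mbox{and}\qquad
R_2(k,\beta)=1-\frac{(k-2)\beta}{\max\{k,\,2+k\beta\}}\;.$$

\begin{theorem}[\cite{KMS98} for $R_1$, \cite{DKYY26} for $R_2$]\label{T-round}
Let $R\in\{R_1,R_2\}$, and fix reals $k>2$, $0<\beta\le1$ and $\eps>0$. In a
vector $k$-colorable graph with $n$ vertices and average degree $O(n^\beta)$, one
can find an independent set of size $\Omega(n^{R(k,\beta)-\eps})$ in polynomial
time.
\end{theorem}

For $R_1$, this form appears in \cite{HNZ02}. The statement in \cite{DKYY26}
assumes that the maximum degree is at most $n^\beta$ and that the vector coloring
is given. To pass to our form, discard the vertices whose degree exceeds twice
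the average, increase $k$ slightly, do the same to $\beta$ if $\beta<1$, and use
the continuity of $R_2$.

If $p=1$ and the promise of Theorem~\ref{T-increment} holds, then \increment\
returns (a) in its first round. Taking $\ell$ slightly larger than $k$, we see
that $R_1(k,1)=2/k$ and $R_2(k,1)=4/(k+2)$ are attainable for every $k\ge2$. In
particular, the exponent 1 is attainable for $1\le k\le2$. The next lemma derives
new exponents from old ones.

\begin{lemma}\label{L-step}
Let $k\ge2$, let $g:[1,\infty)\to[1,\infty)$ be continuous, and let
$R\in\{R_1,R_2\}$. Suppose that $\lambda>0$ and $0<d\le a$ satisfy
\begin{align}
g\Bigl(\frac k{1+\theta}\Bigr)+\lambda\ln\theta\;&\le\;d
\qquad\mbox{for all }0<\theta\le k-1\;,\label{E-dense}\\
a\,R(k,d/a)\;&\ge\;1\;.\label{E-sparse}
\end{align}
Put $\theta_*=e^{-(a-d)/\lambda}$. If $1/g(k')$ is attainable for $k'$ whenever
$1\le k'\le k/(1+\theta_*/2)$, then $1/a$ is attainable for $k$.
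\end{lemma}

\begin{proof}
Fix a small rational $\eps>0$ and a rational $\ell\in[(1+\eps)k,(1+2\eps)k]$. We
write $o_\eps(1)$ for quantities that are independent of the input and tend to 0
with $\eps$. Let the input graph have $n$ vertices, where $n$ is large, and put
$s=n^{1/a}$. Choose a rational $p\le1$ with $p=\Theta(s^{d-a})$, and an odd
integer $j=\lambda\ln s+O(1)$. Then $\Lambda=O(\log n)$ and
$\theta_0\to\theta_*$, so we may assume that $\theta_0\ge\frac34\theta_*$. Run
\increment. With probability $\Omega(1/\log n)$ it succeeds, in one of two ways.

If it returns $W$, then $G[W]$ is vector $\ell$-colorable, has $\Omega(n)$
vertices, and has average degree at most $pn=O(n^{d/a})$. By
Theorem~\ref{T-round} and (\ref{E-sparse}), we find an independent set of size
$\Omega(n^{1/a-o_\eps(1)})$.

Suppose that it returns $\theta$ and $B$ that satisfy (\ref{E-true}). As $\theta$
lies between two positive constants, $\theta^j=\Theta(s^{\lambda\ln\theta})$, and
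so
$$|B|\;=\;\Omega\bigl(s^{\,d-\lambda\ln\theta}/\log n\bigr)\;.$$
Let $k'$ be $(1+\eps)\ell/(1+\theta)$, rounded up to a multiple of $\eps$. Then
$k'\ge1$, and $G[B]$ has an independent set of size at least $|B|/k'$. Let
$\theta'=\min\{\theta,k-1\}$. We have $\theta'\ge\frac34\theta_*$,
$\ln\theta\le\ln\theta'+o_\eps(1)$ and $|k'-k/(1+\theta')|\le o_\eps(1)$. Hence
$k'\le k/(1+\theta_*/2)$ if $\eps$ is small enough. By (\ref{E-dense}) and the
uniform continuity of $g$ on $[1,k]$,
$$d-\lambda\ln\theta\;\ge\;g(k')-o_\eps(1)\;.$$
There are only finitely many possible values of $k'$, and we have an algorithm
for each of them. Running it on $G[B]$ gives an independent set of size
$\Omega(|B|^{1/g(k')-\eps})=\Omega(s^{1-o_\eps(1)})$.

We repeat the whole process $O(\log n)$ times and keep the largest independent
set found.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-indep}]
Let $g(k)=\max\{1,\log k\}$. We know that $1/g(k)$ is attainable for $k\le2$. By
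induction, it is enough to show that it is attainable for a given $k>2$ if it is
attainable throughout $[1,8k/9]$. Let $t=\log k$. We apply Lemma~\ref{L-step}
with $R=R_1$ and
$$a=t\;,\qquad\lambda=\frac1{2\ln2}\;,\qquad
d=\max\Bigl\{t-1\,,\;1+\frac12\log(k-1)\Bigr\}\;.$$
As $4(k-1)\le k^2$, we have $t-1\le d\le t$. Thus $\theta_*=4^{d-t}\ge1/4$, and
$k/(1+\theta_*/2)\le8k/9$.

Here $\lambda\ln\theta=\log\sqrt\theta$. Condition (\ref{E-dense}) holds because,
for $0<\theta\le k-1$,
$$\log\frac{k\sqrt\theta}{1+\theta}\;\le\;\log\frac k2\;=\;t-1
\qquad\mbox{and}\qquad1+\log\sqrt\theta\;\le\;1+\frac12\log(k-1)\;.$$

Condition (\ref{E-sparse}) says that $(1-2/k)d\le t-1$. If $k\le4$, this follows
from $d\le t$ and $k\le2t$. If $d=t-1$, it is obvious. In the remaining case
$t\ge2$ and $d\le1+t/2$, so it is enough to check that
$f(t)=t/2+(t+2)2^{-t}\ge2$. This is true because $f$ is convex for $t\ge2$,
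$f(2)=2$ and $f'(2)=\frac34-\ln2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-small}]
We apply Lemma~\ref{L-step} once, with $R=R_2$ and $g(k)=\max\{1,(k+2)/4\}$. We
have seen that $1/g(k')$ is attainable for all $k'\ge1$. For a parameter
$0<\tau<1$, let
$$\lambda=\frac{k\tau}{4(1+\tau)^2}\qquad\mbox{and}\qquad
\psi(\theta)=\frac12+\frac k{4(1+\theta)}+\lambda\ln\theta\;.$$
The left side of (\ref{E-dense}) is $\psi(\theta)$ for $\theta\le k/2-1$, and
$1+\lambda\ln\theta$ for $\theta\ge k/2-1$. Since
$\theta\psi'(\theta)=\lambda-k\theta/(4(1+\theta)^2)$, the function $\psi$
increases on $(0,\tau]$, decreases on $[\tau,1/\tau]$, and then increases. Hence
(\ref{E-dense}) holds whenever
$$d\;\ge\;\max\{\psi(\tau)\,,\;1+\lambda\ln(k-1)\}\;.$$
By the definition of $R_2$, condition (\ref{E-sparse}) is equivalent to
\begin{equation}\label{E-either}
a\ge1+(1-2/k)d\qquad\mbox{or}\qquad2a(a+d-1)\ge kd\;.
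\end{equation}
For $k=5,6,7$ the following values satisfy the second alternative. (Columns three
and four are rounded up, and column seven is rounded down.)
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}\hline
$k$&$\tau$&$\psi(\tau)$&$1+\lambda\ln(k-1)$&$d$&$a$&$2a(a+d-1)$&$kd$\\ \hline
5&0.21&1.2533&1.2486&1.254&1.649&6.276&6.270\\
6&0.24&1.3756&1.3769&1.377&1.853&8.264&8.262\\
7&0.25&1.5119&1.5017&1.512&2.059&10.587&10.584\\ \hline
\end{tabular}
\end{center}
For $8\le k\le14$ take $\tau=1/4$, so that $\lambda=0.04k$, and take
$d=0.5+0.145k$. Then $\psi(\tau)=0.5+(0.2-0.04\ln4)k<d$. Also
$1+\lambda\ln(k-1)<d$, as $k(0.145-0.04\ln(k-1))>0.53$ for each of these seven
values of $k$. Finally, $a=a_k$ is larger than $d$ and satisfies the first
alternative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-growing}]
Let $t=\log k$, and let $h$ be an integer, chosen below, with $1\le h\le\log n$.
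Take $\eps=1/20$, $p=2^{-h}$, and $j\in\{h+1,h+2\}$ odd. Then $\theta_0\ge1/2$.

Start with $G_0=G$ and $\ell_0=2k$. In stage $i$, run \increment\ on $G_i$ with
$\ell=\ell_i$. Stop if it fails or returns a set $W$. If it returns
$(\theta_i,B_i)$, let $G_{i+1}=G[B_i]$, and let $\ell_{i+1}$ be
$(1+\eps)^2\ell_i/(1+\theta_i)$, rounded up to a multiple of $\eps$. Since
$1/2\le\theta_i\le\ell_i-1$ and $(1+\eps)^3<\sqrt{3/2}$,
$$1\;<\;\ell_{i+1}\;\le\;\frac{(1+\eps)^3\ell_i}{1+\theta_i}\;\le\;
\frac{\ell_i}{\sqrt{1+\theta_i}}\;.$$
Therefore $\prod_i(1+\theta_i)\le4k^2$, and there are $O(t)$ stages. Each stage
loses a factor of $2^{O(t+h)}$ in the number of vertices, apart from the factor
$\theta_i^j$. If the process ends with a set $W$, then $\rho(W)\le2^{-h}$ and
$$|W|\;\ge\;n\cdot2^{-O(t(t+h))}\prod_i\theta_i^{-j}\;\ge\;
n\cdot2^{-O(t(t+h))}(4k^2)^{-j}\;\ge\;n\cdot2^{-Ct(t+h)}\;,$$
for an absolute constant $C\ge1$.

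The promise of Theorem~\ref{T-increment} holds in stage 0, and (\ref{E-true}) in
stage $i$ implies the promise in stage $i+1$. The process therefore ends with a
set $W$ with probability at least $(k\log n)^{-O(t)}$. For $t\le\sqrt{\log n}$
this is $n^{-O(1)}$, so polynomially many repetitions suffice.

Let $c=1/(4C)$ and $h=\lfloor c\log n/t\rfloor$. If $t\le c\sqrt{\log n}$, then
$c\log n/t\ge4t$, so $h\ge t$. Hence $|W|\ge n2^{-2Cth}\ge\sqrt n\ge2^h$. The
minimum degree greedy algorithm attains Tur\'an's bound, and so finds an
independent set in $G[W]$ of size at least
$|W|/(1+\rho(W)|W|)\ge2^{h-1}\ge\frac14n^{c/t}$.
\end{proof}

\section{Two coloring tools of Blum}
\label{S-Blum}

We write $N(x)$ for the set of neighbors of $x$, and $N(X)=\bigcup_{x\in X}N(x)$.

\begin{lemma}[\cite{Blu94}]\label{L-Blum}
Fix $k$ and $0<\alpha<1$. Suppose that a polynomial time algorithm finds, in
every $k$-colorable graph on $n$ vertices, either
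\begin{enumerate}
\item an independent set of size $\Omega(n^{1-\alpha})$, or
\item a nonempty independent set $X$ with $|N(X)|\le n^\alpha|X|$.
\end{enumerate}
Then $k$-colorable graphs can be colored with $O(n^\alpha)$ colors in polynomial
time.
\end{lemma}

\begin{proof}
As long as at least $n/2$ vertices remain and the second outcome occurs, set $X$
aside and delete $X\cup N(X)$. Either the first outcome occurs at some point, or
the sets put aside form an independent set of size at least $n/(2+2n^\alpha)$. We
can thus always find a color class of size $\Omega(n^{1-\alpha})$. It takes
$O(n^\alpha)$ such classes to halve the number of vertices, and these bounds form
a geometric series.
\end{proof}

Either outcome is called {\em progress}. The second tool is Blum's method of
making progress from a large monochromatic set, which we adapt to four colors. We
use the theorem of \cite{DKYY26} that a 3-colorable graph on $n$ vertices can be
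colored with $O(n^{0.1537})$ colors in polynomial time.

\begin{lemma}\label{L-mono}
Let $X$ be a set of at least $n^{0.528}$ vertices of an $n$-vertex graph $G$. If
$X$ is monochromatic in some 4-coloring of $G$, then, given $X$, we can make
progress with $\alpha=3/10$ in polynomial time.
\end{lemma}

\begin{proof}
The set $X$ is independent, so we are done if $|N(X)|\le n^{0.828}$. Otherwise,
note that $G[N(X)]$ is 3-colorable, and color it. The largest color class has
size $\Omega(n^{0.828\cdot0.8463})=\Omega(n^{0.7})$.
\end{proof}

\section{The coloring algorithms}
\label{S-color}

For $k\ge5$ we simply remove the independent sets of Section~\ref{S-indep} one
after the other. For $k=4$ we use the algorithm below. Halperin {\em et al.\/}
\cite{HNZ02} bound the number of common neighbors of two vertices, and we do so
for three. The gain comes from the fact that few triples need to be counted,
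because each vertex is strongly correlated with few others. The idea of rounding
the set of vertices that are correlated with a given vertex is taken from
\cite{Chl07,BHL26}. In the description, $\eta>0$ is a small rational constant and
$n$ is large.

\noindent\hrulefill

\noindent{\bf Algorithm \fourcolor:}\\[3pt]
{\bf Input:} A 4-colorable graph $G=(V,E)$ on $n$ vertices.\\
{\bf Output:} Progress, in the sense of Lemma~\ref{L-Blum}, with $\alpha=3/10$.
\begin{enumerate}
\item Let $D=\lceil n^{0.749}\rceil$, and let $H$ be the set of vertices of degree
at least $D$. If $|H|<n/2$, apply Theorem~\ref{T-round} to $G[V\setminus H]$. This
makes progress, as $R_2(4,0.749)>0.7001$. Otherwise, fix a set $N_x$ of exactly
$D$ neighbors of each $x\in H$.

\item Call a triple of vertices {\em heavy\/} if it has at least $n^{0.528}$
common neighbors, and {\em light\/} otherwise. Try Lemma~\ref{L-mono} on the
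common neighborhood of each heavy triple, and stop if progress is made. If a
triple receives three distinct colors in a 4-coloring, its common neighborhood is
monochromatic. We may therefore assume from now on that every such triple is
light.

\item Find $Y\in\cP(G)$, and $Y^y\in\cP(G)$ for every $y\in V$, such that
$$Y_{zz}\ge\tfrac14-\eta\qquad\mbox{and}\qquad Y^y_{zz}\ge4Y_{yz}-\eta
\qquad\mbox{for all }y,z\in V\;.$$
If $I_1,\ldots,I_4$ are the classes of a 4-coloring, then
$Y=\frac14\sum_i\one_{I_i}\one_{I_i}^T$, together with
$Y^y=\one_{I_i}\one_{I_i}^T$ for $y\in I_i$, satisfies these inequalities with
slack $\eta$. A solution can thus be found in polynomial time, as in
Section~\ref{S-increment}. Let $B(y)=\{z\mid Y_{yz}\ge\frac1{12}-2\eta\}$. By
Lemma~\ref{L-vector}, applied to $Y^y$, the graph $G[B(y)]$ is vector
$\ell$-colorable for $\ell=3/(1-27\eta)$.

\item Suppose that $b=|B(y)|\ge n^{0.858}$ for some $y$. Let $\beta=\sqrt{2/3}$.
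If the maximum degree of $G[B(y)]$ is at most $b^\beta$, apply
Theorem~\ref{T-round} to it. Otherwise, apply the theorem to its largest
neighborhood, which is vector $(\ell-1)$-colorable \cite{KMS98}. Up to an
arbitrarily small loss in the exponent, we get an independent set of size
$b^{R_2(\ell,\beta)}$ or $b^{2\beta/(\ell-1)}$. Both exponents tend to $\beta$ as
$\eta\to0$. Since $0.858\beta>0.7005$, this is progress if $\eta$ is small enough.

\item Otherwise, for every $x\in H$ and $y\in N_x$, let $S_{xy}=N_x\cap B(y)$, and
run the algorithm of Theorem~\ref{T-indep} on $G[S_{xy}]$ with $k=2.05$. By
Claim~\ref{C-count} below, and as $0.749/\log2.05>0.72$, one of these runs makes
progress.
\end{enumerate}
\noindent\hrulefill

\begin{claim}\label{C-count}
In step~5, one of the sets $S_{xy}$ has at least $\eta D/2$ vertices and contains
an independent set of size $(\frac12-o(1))|S_{xy}|$.
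\end{claim}

\begin{proof}
As $Y\in\cP(G)$, there are a unit vector $u_0$ and vectors $u_z$ such that
$u_y\cdot u_z=Y_{yz}$ and $u_0\cdot u_z=Y_{zz}$. Fix $x\in H$, and let $w$ be the
average of $u_y$ over $y\in N_x$. Then $w\cdot u_x=0$, so
$w\cdot(u_0-u_x)\ge\frac14-\eta$. Also $\|u_0-u_x\|^2=1-Y_{xx}\le\frac34+\eta$.
By the Cauchy-Schwarz inequality,
$$\frac1{D^2}\sum_{y,z\in N_x}Y_{yz}\;=\;\|w\|^2\;\ge\;
\frac{(1/4-\eta)^2}{3/4+\eta}\;\ge\;\frac1{12}-\eta\;.$$
Since $Y_{yz}\le1$, it follows that $\sum_{y\in N_x}|S_{xy}|\ge\eta D^2$. Call the
pair $(x,y)$ {\em rich\/} if $|S_{xy}|\ge\eta D/2$. For each $x\in H$, at least
$\eta D/2$ vertices $y\in N_x$ give a rich pair.

Consider the quadruples $(x,y,z,z')$ in which $(x,y)$ is rich and
$z,z'\in S_{xy}$. There are at least $\frac n2(\eta D/2)^3=\Omega(n^{3.247})$ of
them. In each of them $z,z'\in B(y)$, and $x$ is a common neighbor of $y$, $z$
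and $z'$. The number of those in which $(y,z,z')$ is light is thus at most
$n\cdot n^{2\cdot0.858}\cdot n^{0.528}=n^{3.244}$. Hence, for some rich pair
$(x,y)$, only an $o(1)$ fraction of the pairs $z,z'\in S_{xy}$ form a light
triple with $y$.

Fix a 4-coloring in which $x$ has color 4 and $y$ has color 3. Let $q_i$ be the
fraction of $S_{xy}$ that has color $i$. Then $q_4=0$. If $z$ has color 1 and
$z'$ has color 2, then $(y,z,z')$ is light, by step~2. Thus $q_1q_2=o(1)$, so
$\min\{q_1,q_2\}=o(1)$, and two colors cover all but an $o(1)$ fraction of
$S_{xy}$.
\end{proof}

Applying Lemma~\ref{L-Blum} to \fourcolor\ and to the algorithms of
Theorems~\ref{T-indep} and~\ref{T-small}, we obtain our coloring bounds.

\begin{theorem}\label{T-color}
For every fixed integer $k\ge3$ and every $\eps>0$, a $k$-colorable graph on $n$
vertices can be colored with $O(n^{1-1/\log_2k+\eps})$ colors in randomized
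polynomial time. For $k=4$, the number of colors can be reduced to $O(n^{3/10})$.
For $5\le k\le14$, it can be reduced to $O(n^{1-1/a_k+\eps})$, where $a_k$ is as
in Theorem~\ref{T-small}. In particular, for $k=5,6,7,8$ it is $O(n^{0.394})$,
$O(n^{0.461})$, $O(n^{0.515})$ and $O(n^{0.555})$, respectively.
\end{theorem}

We finally turn to graphs whose chromatic number is not bounded.

\begin{theorem}\label{T-approx}
Minimum coloring and maximum independent set can both be approximated, in
randomized polynomial time, within a ratio of $n/2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

\begin{proof}
Let $c$ be as in Theorem~\ref{T-growing}, let $n$ be large, and let
$k=2^{\lfloor(c/2)\sqrt{\log n}\rfloor}$. If the graph has an independent set of
size at least $n/k$, that theorem finds one of size $2^{\Omega(\sqrt{\log n})}$.
If it does not, a single vertex is within a ratio of $n/k$ of the optimum.

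If the graph is $k$-colorable, the theorem applies to each of its induced
subgraphs with at least $\sqrt n$ vertices. We can thus remove independent sets
of size $2^{\Omega(\sqrt{\log n})}$ until fewer than $\sqrt n$ vertices remain,
and give each of these its own color. This uses $n/2^{\Omega(\sqrt{\log n})}$
colors. If the graph is not $k$-colorable, any coloring is within a ratio of
$n/k$ of the optimum. In both problems we run the algorithm, and fall back on the
trivial solution if it fails.
\end{proof}

\section{Concluding remarks}
\label{S-concl}

The main open problem is whether $O(n^\eps)$ colors can be achieved for every
fixed $k$ and $\eps$. By Appendix~\ref{A-tight}, it would be enough to replace the
numerator 1 in Theorem~\ref{T-indep} by arbitrarily large constants, for large
$k$. We do not know how to replace it by any larger constant.

Theorem~\ref{T-small} uses Lemma~\ref{L-step} only once, so that the numbers can
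be checked by hand. We expect that iterating the lemma would lower them a little
further.

Khot and Ponnuswami \cite{KP06} show that, unless NP has randomized
quasi-polynomial time algorithms, the ratio in Theorem~\ref{T-approx} cannot be
improved to $n/2^{(\log n)^{3/4+\eps}}$. Tulsiani \cite{Tul09} constructs
integrality gaps of $n/2^{O(\sqrt{\log n\log\log n})}$ for the Lasserre hierarchy.
Is $1/2$ the correct exponent of $\log n$? It would also be interesting to obtain
our ratio by a deterministic polynomial time algorithm.

\appendix

\section{On the tightness of Theorem~\ref{T-indep}}
\label{A-tight}

The following lemma is an application of the randomized graph products of Berman
and Schnitger \cite{BS92}.

\begin{lemma}
Suppose that for every $C$ there is a $K\ge2$ for which $C/\log K$ is attainable.
Then the exponent 1 is attainable for every $k$. Consequently, $k$-colorable
graphs can be colored with $O(n^\eps)$ colors in polynomial time, for all fixed
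$k$ and $\eps>0$.
\end{lemma}

\begin{proof}
Fix $k\ge2$ and $0<\eps<1$. Take $C=7\eps^{-1}\log k$ and the corresponding $K$.
No exponent above 1 is attainable, so $K\ge k^7$. Let $r\ge1$ be the largest
integer with $2k^r\le K$. Then $\log K\le3r\log k$, so $C/\log K>2/(\eps r)$.

Let $G=(V,E)$ have $n$ vertices and an independent set $I$ of size at least
$n/k$. Form a graph $G'$ on $N=\lceil n^{1+\eps r}\rceil$ independent uniform
samples from $V^r$. Two samples are adjacent if their entries in some coordinate
are adjacent in $G$. The samples that lie in $I^r$ form an independent set, and
with probability $1-o(1)$ there are at least $N/K$ of them. We can then find an
independent set $J$ of $G'$ of size $\Omega(N^{2/(\eps r)})=\Omega(n^2)$.

Consider a product $V_1\times\cdots\times V_r$ with $|V_i|\le n^{1-\eps}$ for all
$i$. The expected number of samples in it is at most $2n$. By the Chernoff bound,
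it contains $12rn$ samples or more with probability at most $2^{-12rn}$. There are
at most $2^{rn}$ such products, so with probability $1-o(1)$ none of them
contains $J$. One of the $r$ projections of $J$ then has more than $n^{1-\eps}$
vertices, and each projection is independent in $G$. The statement about coloring
follows from Lemma~\ref{L-Blum}.
\end{proof}

\section{The earlier exponents in Table~\ref{T-comparison}}
\label{A-compare}

Write a coloring exponent as $1-1/b_k$. In the second and third rows of the
table, $b_2=1$ and $b_3=1/0.8463$. For $k\ge4$, the number $b_k$ is the least
$a\ge1$ that satisfies (\ref{E-either}), where $d$ reflects the treatment of
vertices of large degree. The second row recurses on a neighborhood, as in
\cite{DKYY26}, and has $d=b_{k-1}$. The third row follows \cite{HNZ02}, and has
$d=(b_{k-2}+v_{k-1})/2$. Here $v_k$ is the corresponding sequence for vector
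$k$-colorable graphs, defined by $v_2=1$ and $d=v_{k-1}$.

If $d\ge(2k-1)/8$, then no $a$ with $1\le a\le(k+1)/4$ satisfies
(\ref{E-either}). By induction, all three sequences exceed $(k+1)/4$. On the
other hand, $a_k<(k+1)/4$ for $8\le k\le14$, and $\log k<(k+1)/4$ for $k\ge15$.
Together with the table, this shows that Theorem~\ref{T-color} improves on these
exponents for every $k\ge4$.

\end{document}
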